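\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\ii}{\mathsf i}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\bG}{\mathbb G}
\newcommand{\bB}{\mathbb B}

\begin{document}

\title[Thermal conductivity of a two-dimensional anharmonic crystal]
{Logarithmic divergence of the thermal conductivity for a two-dimensional anharmonic crystal with momentum exchange}
\author{Claude}
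\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a two-dimensional lattice of unpinned anharmonic oscillators in which neighbouring momenta are swapped at random times, so that energy and momentum are conserved. For a class of even, uniformly convex potentials containing the $\beta$-FPUT potential, we prove that the Green--Kubo thermal conductivity measured up to time $t$ is of exact order $\log t$. The temperature, the noise intensity and the anharmonicity are arbitrary and fixed. The main ingredient is a Boltzmann--Gibbs principle without logarithmic loss, obtained by using the Hamiltonian dynamics to carry the noise from the momenta to the positions. Its proof relies on the decoupling of sound and heat modes, a local equipartition of energy, and cumulant bounds for the Gibbs measure, which is not a product measure.
\end{abstract}

\maketitle

\section{Introduction}
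Fourier's law is expected to fail in low-dimensional crystals that conserve momentum. Mode-coupling theory predicts that the thermal conductivity grows like a power of the system size in one dimension and like its logarithm in two \cite{LLP}. The two-dimensional prediction is hard to test. For Fermi--Pasta--Ulam--Tsingou (FPUT) lattices some simulations find a logarithm \cite{LL} and others a power law \cite{SI}; see \cite{WLH} for a discussion.

Basile, Bernardin and Olla \cite{BBO} made the question accessible by adding to the dynamics a noise that acts on the momenta and conserves energy and momentum. For harmonic interactions they computed the Green--Kubo conductivity of a system of side $N$ and found the order $\log N$ in dimension two. For even anharmonic potentials with $0<c\le V''\le C$ they proved the upper bound $C(\log N)^2$, and they left open whether the conductivity diverges. Bernardin and Gon\c calves \cite{BG} later proved divergence for a related one-dimensional model with exponential interactions. In two dimensions, superdiffusivity has been proved for stochastic lattice gases \cite{LQSY,Yau,LRY,QV}. These lower bounds use an explicit orthogonal basis for a product invariant measure and a noise acting on all the variables. Neither is available for a two-dimensional anharmonic crystal, and to our knowledge the divergence of its conductivity has not been proved at any rate.

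In this article we determine the order of the conductivity for the square lattice with scalar displacements and momentum exchange noise. The main result is that the Green--Kubo conductivity $\kappa_N(t)$ of the torus of side $N$, measured up to time $t$, satisfies
\[
c\log t\le\kappa_N(t)\le C\log t,\qquad t_0\le t\le N^2/t_0 .
\]
Two comments are in order.
\begin{itemize}
\item No parameter is small. In particular $V(r)=c_2r^2/2+c_4r^4/4!$ is allowed for all $c_2>0$ and $c_4\ge0$.
\item The upper bound is the easy half. The lower bound requires the damping rate of a sound wave of wave vector $k$ to be $O(|k|^2)$ in a suitable sense. A single logarithmic loss there would destroy the result.
\end{itemize}

Our starting point is an idea of Hayashi and Olla \cite{HO}, who derive stochastic Burgers equations from a weakly anharmonic chain with the same noise. Since the noise does not move the positions, they write forces as the Liouville operator applied to momenta, and estimate the resulting terms by the noise \cite[Section 4]{HO}. A qualitative form of this transfer goes back to \cite{FFL}. They combine it with an equipartition of energy and with the fact that modes of different velocities do not interact. We develop these three tools at fixed anharmonicity. The transfer then leaves a term which couples the positions to the local kinetic energy, and the noise alone bounds this term only up to a logarithm. We remove the logarithm by applying the transfer a second time and closing a self-consistent inequality, which is possible because the heat capacity is positive.

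Testing the resolvent equation against quadratic functions of the conserved fields is in the spirit of \cite{LQSY}, and of the bounds by quadratic charges in \cite{Pro,Doy}. The static estimates use the Langevin dynamics of gradient fields \cite{FS}, the way of deducing moment bounds from a logarithmic Sobolev inequality due to Marahrens and Otto \cite{MO}, and a cumulant recursion as in \cite{NP}.

Section \ref{sec:model} contains the model, the theorem and the static estimates. In Section \ref{sec:res} we reduce the theorem to a Boltzmann--Gibbs principle. Section \ref{sec:bg} proves this principle up to one estimate, which is established in Sections \ref{sec:dec} and \ref{sec:equi}. The static estimates are proved in the appendices.

\subsection*{Notation}
Let $\Lambda=(\mathbb Z/N\mathbb Z)^2$ and $n=N^2$. Wave vectors $k,l,u,a$ range over $(2\pi/N)\Lambda$, and $\int dk$ means $n^{-1}\sum_k$. Set $\omega_k=(\sum_{i=1}^2|e^{\ii k_i}-1|^2)^{1/2}$. This function is even and subadditive. All integrals of powers of $\omega$ below are estimated by dyadic summation from
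\begin{equation}\label{eq:vol}
\int\one\{0<\omega_k\le s\}\,dk\lesssim s^2 .
\end{equation}
The value $k=0$ is omitted from integrals containing a factor $\omega_k^{-1}$. The constants in $\lesssim$ and $O(\cdot)$ may depend on $V,\beta,\gamma$ and on fixed orders of derivatives or moments. They never depend on $N$, on wave vectors, or on the parameters $\lambda$ and $M$ introduced later. The Euclidean pairing $\langle\cdot,\cdot\rangle$ is extended bilinearly to complex vectors, and $|\cdot|$ is the Hermitian norm (the Hilbert--Schmidt norm for tensors).

\section{Model and Result}\label{sec:model}

\subsection{Microscopic Dynamics}
Let $\bB=\Lambda\times\{1,2\}$ be the set of bonds, where $(x,i)$ joins $x$ to $x+e_i$. The oscillator at $x$ has displacement $q_x\in\mathbb R$ and momentum $p_x\in\mathbb R$. The stretches $r_{x,i}=(\nabla q)_{x,i}=q_{x+e_i}-q_x$ form an element $r$ of $\bG=\nabla\mathbb R^\Lambda\subset\mathbb R^\bB$. The Hamiltonian is
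\[
\cH=\sum_{x\in\Lambda}\frac{p_x^2}2+\sum_{b\in\bB}V(r_b).
\]

\begin{assumption}\label{ass}
The potential $V$ is smooth and even, and $V''\ge c_0>0$. All its derivatives grow at most polynomially, $V^{(4)}$ is bounded, and $V'''(r)^2=o(V(r))$ as $|r|\to\infty$.
\end{assumption}

Let $\Pi$ be the orthogonal projection onto $\bG$. The gradient of a function $F$ on $\bG$ is the vector $DF=(D_bF)_{b\in\bB}\in\bG$, and $\partial_x=\sum_i(D_{x-e_i,i}-D_{x,i})$ is the derivative in $q_x$. For $\gamma>0$ the process $(r(t),p(t))$ has generator $L=A+S$, where
\[
A=\sum_x\big(p_x\partial_x-(\partial_x\cH)\partial_{p_x}\big),\qquad
Sf=\frac\gamma2\sum_{b}(f\circ\sigma_b-f),
\]
and $\sigma_b$ swaps the momenta at the endpoints of $b$. The process is globally defined, since it stays on a compact level set of $\cH$.

\subsection{Equilibrium Measures}
For $\beta>0$, let $E$ be the expectation for the Gibbs measure proportional to $e^{-\beta\cH}$ on $\bG\times\mathbb R^\Lambda$, and $\mathbb E$ the expectation for the corresponding stationary process. In $L^2$ of this measure $A$ is skew-adjoint, and $S$ is bounded, symmetric and nonpositive. The momenta are independent Gaussians, independent of $r$. We call $\mu$ the law of $r$.

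\subsection{Main Result}
The total energy current in the direction $e_1$ is
\[
J=-\frac12\sum_x(p_x+p_{x+e_1})V'(r_{x,1}).
\]
The Green--Kubo conductivity at time $t$ and its Laplace version are
\[
\kappa_N(t)=\frac{\beta^2}{2tn}\,\mathbb E\Big[\Big(\int_0^tJ(s)ds\Big)^2\Big],\qquad
\hat\kappa_N(\lambda)=\frac{\beta^2}{n}\int_0^\infty e^{-\lambda t}\,\mathbb E[J(t)J(0)]\,dt .
\]

\begin{theorem}\label{thm}
Let $V$ satisfy Assumption \ref{ass} and let $\beta,\gamma>0$. There are $c,C,t_0>0$, depending only on $V,\beta,\gamma$, such that for all $N$
\begin{align}
c\log(1/\lambda)\le\hat\kappa_N(\lambda)&\le C\log(1/\lambda)&&\text{if } N^{-2}\le\lambda\le1/t_0,\label{eq:lap}\\
c\log t\le\kappa_N(t)&\le C\log t&&\text{if } t_0\le t\le N^2/t_0.\label{eq:time}
\end{align}
\end{theorem}

\begin{remark}
One may let $N\to\infty$ first. One may also take $t$ proportional to $N$, which is the finite-size conductivity of \cite{BBO}, and obtain the order $\log N$. The total energy current carried by the swaps is a martingale of variance $O(tn)$, so including it does not affect \eqref{eq:time}. The model of \cite{BBO} has vector displacements and a diffusive noise; ours is its scalar analogue with the noise of \cite{FFL,HO}. We make no claim for $\gamma=0$ or for potentials that are not even.
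\end{remark}

Rescaling $(r,p)$ and replacing $V$ by $\beta V(\cdot/\sqrt\beta)$, we assume from now on that $\beta=1$. We also fix $\lambda\in[N^{-2},\lambda_0]$, with $\lambda_0$ a small constant.

\subsection{Some equilibrium relations}
Put $\phi_k=\omega_k^{-1}\nabla e^{\ii k\cdot x}$ for $k\ne0$, $\phi_0=0$, and
\[
\hat r_k=\langle\phi_k,r\rangle,\qquad \hat V'_k=\langle\phi_k,V'(r)\rangle,\qquad
D_k=\langle\phi_k,D\rangle,\qquad\delta_k=\hat V'_k-D_k .
\]
Let $\theta_x=p_x^2-1$, and let $U_x$ be $\frac12\sum_{b\ni x}V(r_b)$ minus its mean. We write $\hat p_k=\sum_xe^{\ii k\cdot x}p_x$, and likewise $\hat\theta_k$ and $\hat U_k$. With $\partial_x^*=\partial_x\cH-\partial_x$,
\[
\sum_xe^{\ii k\cdot x}\partial_x=\omega_kD_k,\qquad\sum_xe^{\ii k\cdot x}\partial^*_x=\omega_k\delta_k,\qquad E[(\delta_kF)G]=E[F\,D_kG].
\]
The operators $\delta_k$ commute, and for $k\ne0$
\begin{equation}\label{eq:comm}
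\hat r_k\delta_aF=\delta_a(\hat r_kF)+n\one_{a=-k}F,\qquad
D_a\delta_uF=\delta_uD_aF+\langle\phi_a,V''(r)\phi_u\rangle F .
\end{equation}
A function \emph{has wave vector $k$} if translations multiply it by the same phases as $\hat p_k$. Its mean then vanishes unless $k=0$. The words \emph{even} and \emph{odd} refer to $r\mapsto-r$. We use the norms
\[
\|F\|^2=\frac1nE|F|^2,\qquad\|F\|_{(m)}^2=\sum_{j\le m}\|D^jF\|^2,
\]
and note that $|DF|^2=\int|D_aF|^2da$.

Let $\cN=\int\delta_aD_{-a}\,da$, let $\cN^{-1}F=\int_0^\infty e^{-t\cN}(F-EF)dt$, and define the bracket
\[
\{F,G\}=\langle D\cN^{-1}F,DG\rangle .
\]
The \emph{elementary observables} are $\sum_xe^{\ii k\cdot x}\psi(r_{x,i})$, where $\psi$ is $1$, the identity, or some $V^{(j)}$, $j\ge0$. A \emph{bracket of order $m$} is obtained from $m$ elementary observables by $m-1$ bracket operations. It has a wave vector and a parity.

\begin{proposition}\label{prop:static}
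A bracket $F$ of order $m$ is smooth with polynomially growing derivatives, and $|EF|\le C_mn$, where $C_m$ depends only on $m$ and $V$.
\end{proposition}

The proof is given in Appendix \ref{app:static}. The next two lemmas, proved in Appendix \ref{app:aux}, turn this bound into the calculus used in the rest of the paper.

\begin{definition}
A family of functions of $r$ \emph{belongs to $\cO$} if, for some $C$ independent of all indices of the family (including $N,\lambda,M$), each member has the form
\[
G=\sum_{1\le s\le C}n^{1-s}\sum_{k_1+\dots+k_s=k}P_{k_1,\dots,k_s}.
\]
Here $k$ is the wave vector of $G$, and $P_{k_1,\dots,k_s}$ is a linear combination, with coefficients of total modulus at most $C$, of products $F_1\cdots F_s$ in which $F_j$ is a bracket of order at most $C$ and wave vector $k_j$.
\end{definition}

We write $G\in\varepsilon\cO$ if $G/\varepsilon\in\cO$. An \emph{average} is a linear combination of functions with the same wave vector whose coefficients have bounded total modulus. A \emph{convolution} is an integral $\int G_aG'_a\,da$ in which $G_a$ and $G'_a$ have wave vectors $k+a$ and $k'-a$. No regularity in $a$ is required.

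\begin{lemma}\label{lem:O}
\begin{enumerate}
\item[(a)] $\cO$ is stable under averages, convolutions, the derivatives $D_a$, and taking even and odd parts.
\item[(b)] If $G\in\cO$, then $G=EG+\int\delta_aG_a\,da$ with $G_a\in\cO$. Joint cumulants of any fixed order of elements of $\cO$ are $O(n)$.
\item[(c)] For each $m$ there is $m'$ such that $\|\int\delta_aF_a\,da\|_{(m)}^2\lesssim\int\|F_a\|_{(m')}^2da$ for all smooth $F_a$ with polynomially growing derivatives.
\end{enumerate}
\end{lemma}

Define a weight $\rho$ by
\begin{equation}\label{eq:rho}
\rho_k=\frac{\one\{\sqrt\lambda\le\omega_k\le1\}}{Z\,\omega_k},\qquad\int\rho_k^2\,dk=1 .
\end{equation}
Then $\int\rho_k\omega_k^{-1}dk=Z$ is of order $\sqrt{\log(1/\lambda)}$. Let $\cO_\rho$ be the class of families
\begin{equation}\label{eq:Y}
Y=G+\int\rho_k\hat r_kG_k\,dk,\qquad G,G_k\in\cO,
\end{equation}
in which all terms have the same wave vector.

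\begin{lemma}\label{lem:Y}
\begin{enumerate}
\item[(a)] $\cO_\rho$ is stable under averages and under convolution with $\cO$. If $Y_a\in\cO_\rho$ has wave vector $u-a$, then $\int D_aY_a\,da$ and $\int\delta_aY_a\,da$ belong to $\cO_\rho$.
\item[(b)] If $Y$ in \eqref{eq:Y} has wave vector $u$, then $Y=EY+\alpha\rho_u\hat r_u+Y^\circ$, where
\[
|EY|\lesssim n\one_{u=0},\quad\alpha=\frac{EG_u}n=O(1),\quad\|Y^\circ\|_{(m)}\lesssim1,\quad Y^\circ=\int\delta_aY_a\,da,\ \ Y_a\in\cO_\rho .
\]
If $Y$ is even, one can take $\alpha=0$.
\end{enumerate}
\end{lemma}

When we expand an even or odd function by these lemmas, we take the coefficients of $\delta_a$ of the opposite parity, and equal to zero for $a=0$. By (b),
\begin{equation}\label{eq:int}
\int\|Y_u\|_{(m)}^2\,du\lesssim1\qquad\text{if $Y_u\in\cO_\rho$ has wave vector $u_0-u$.}
\end{equation}

A \emph{kernel} is a family $K(\mathbf x)$, $\mathbf x\in\Lambda^s$, of functions of $r$ that is covariant under translations. We write $K(\mathbf x)=\int e^{\ii\mathbf k\cdot\mathbf x}\check K(\mathbf k)d\mathbf k$, so that $\check K(\mathbf k)$ has wave vector $-\sum_jk_j$, and we set
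\[
\|K\|^2=\sum_{\mathbf x}\|K(\mathbf x)\|^2=\int\|\check K(\mathbf k)\|^2d\mathbf k,\qquad
\|K\|_-^2=\int\frac{\|\check K(\mathbf k)\|^2}{\lambda+\sum_j\omega_{k_j}^2}\,d\mathbf k .
\]
The norms $\|K\|_{(m)}$ are defined in the same way. A kernel is \emph{regular} if $\check K\in\cO_\rho$. Regular kernels satisfy $\|K\|_{(m)}\lesssim1$ by \eqref{eq:int}. By Lemma \ref{lem:Y}(a), regularity is preserved by
\begin{itemize}
\item shifting a variable, restricting to $x_j=x_{j'}$, and passing to $\one_{z=x_j}K(\mathbf x)$ on $\Lambda^{s+1}$;
\item applying $D_b$ or multiplying by $V'(r_b)$, where $b$ is a given bond at $x_j$; hence also by $\partial_{x_j}$ and $\partial^*_{x_j}$.
\end{itemize}
Finally, subadditivity of $\omega$ gives
\begin{equation}\label{eq:emb}
\|\one_{z=x_j}K\|_-\lesssim\|K\|_- .
\end{equation}

\section{Resolvent decomposition}\label{sec:res}
Let $w=(\lambda-L)^{-1}J$ and $\|f\|_+^2=n^{-1}E[\bar f(\lambda-S)f]$. Then
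\[
\kappa:=\hat\kappa_N(\lambda)=\frac1nE[wJ]=\|w\|_+^2 .
\]
Write $J=\sum_xp_xj(x)$. The coefficients $\check j(k)$ are odd elements of $\cO$, so $\|\check j(k)\|\lesssim1$. Since $S\hat p_k=-\frac\gamma2\omega_k^2\hat p_k$, the Cauchy--Schwarz inequality gives
\[
\kappa\le\frac1nE[J(\lambda-S)^{-1}J]=\int\frac{\|\check j(k)\|^2}{\lambda+\gamma\omega_k^2/2}\,dk\lesssim\log(1/\lambda),
\]
which is the upper bound in \eqref{eq:lap}.

For the lower bound we study the linear functional
\[
\cW(F)=\frac{E[wF]}{n(1+\sqrt\kappa)} .
\]
Our test functions $f$ are smooth, with $f,Af\in L^2$, and so belong to the domain of $A$. The resolvent equation gives $E[wAf]=E[Jf]-E[w(\lambda-S)f]$, whence
\begin{equation}\label{eq:res}
\Big|\cW(Af)-\frac{E[Jf]}{n(1+\sqrt\kappa)}\Big|\le\|f\|_+ .
\end{equation}
The generator commutes with translations and with the \emph{reflection} $(q_x,p_x)\mapsto(q_{-x},p_{-x})$, which changes the sign of $J$. Thus $w$ is translation invariant and changes sign under the reflection, and
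\begin{equation}\label{eq:sym}
\cW(F)=0\qquad\text{if $F$ is reflection invariant.}
\end{equation}
From now on, the wave vectors of families appearing inside $\cW$ are such that the total wave vector is zero. The main estimate is the following.

\begin{proposition}[Boltzmann--Gibbs principle]\label{prop:bg}
If $Y_{a,a',a''}\in\cO_\rho$ is odd, then
\[
\Big|\cW\Big(\iiint\delta_a\delta_{a'}\delta_{a''}Y_{a,a',a''}\,da\,da'\,da''\Big)\Big|\lesssim1 .
\]
\end{proposition}

We postpone its proof and deduce Theorem \ref{thm}.

\subsection{Contribution of the sound modes}
For phases $\zeta_k$ to be chosen, let
\[
f=\int\zeta_k\rho_k\,\omega_k^{-1}\hat p_{-k}\hat r_k\,dk,\qquad\text{so that}\qquad
Af=\int\zeta_k\rho_k\big(\hat p_{-k}\hat p_k-\hat V'_{-k}\hat r_k\big)dk .
\]
Since $\|\hat r_k\|\lesssim1$ and $\omega_k^2\ge\lambda$ on the support of $\rho$, we have $\|f\|_+\lesssim1$.

Applying Lemma \ref{lem:O}(b) three times, and using that odd functions have mean zero, we get
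\[
\hat r_{-k}=\Gamma_k\hat V'_{-k}+R_k,\qquad R_k=\iiint\delta_a\delta_{a'}\delta_{a''}G_{k,a,a',a''},
\]
with a constant $\Gamma_k$ and even $G_{k,a,a',a''}\in\cO$. For $k\neq0$, integration by parts gives $E[\hat V'_{-k}\hat r_k]=n$ and $E[R_k\hat r_k]=0$. Hence $\Gamma_k=\|\hat r_k\|^2\ge\|\hat V'_k\|^{-2}\gtrsim1$. By \eqref{eq:sym}, $\cW$ vanishes on $\hat p_{-k}\hat p_k$ and on $\hat r_{-k}\hat r_k$. Moving $\hat r_k$ to the right by \eqref{eq:comm}, we obtain
\[
\cW(Af)=\cW\Big(\int\frac{\zeta_k\rho_k}{\Gamma_k}\hat r_kR_k\,dk\Big)
=\cW\Big(\iiint\delta_a\delta_{a'}\delta_{a''}Y_{a,a',a''}+\iint\delta_a\delta_{a'}G'_{a,a'}\Big)
\]
with $Y\in\cO_\rho$ odd and $G'\in\cO$ even. Expand $G'$ once more. Its mean contributes a combination of the reflection invariant functions $\delta_a\delta_{-a}1$, and the rest has the form of the first term. Proposition \ref{prop:bg} gives $|\cW(Af)|\lesssim1$, so by \eqref{eq:res}
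\begin{equation}\label{eq:low}
n^{-1}|E[Jf]|\lesssim1+\sqrt\kappa .
\end{equation}

Let $F_i(k)=n^{-1}\sum_xe^{-\ii k\cdot x}E[V'(r_{x,i})\hat r_k]$. Then
\[
n^{-1}E[J\hat p_{-k}\hat r_k]=-\tfrac12(1+e^{-\ii k_1})F_1(k),
\]
and $|1+e^{-\ii k_1}|\ge1$ on the support of $\rho$. The identity $E[\hat V'_{-k}\hat r_k]=n$ implies $|F_1|+|F_2|\ge1$, and exchanging the two axes exchanges $F_1$ and $F_2$. Thus, for a suitable choice of $\zeta_k$,
\[
\frac1nE[Jf]\ge\frac12\int\frac{\rho_k}{\omega_k}|F_1(k)|\,dk\ge\frac Z4\gtrsim\sqrt{\log(1/\lambda)} .
\]
Together with \eqref{eq:low}, this proves the lower bound in \eqref{eq:lap} for small $\lambda$.

\subsection{From the Laplace transform to fixed times}
Let $v(s)^2=2s\kappa_N(s)$. Take $\lambda=1/t$. By Dynkin's formula, $\int_0^sJ$ is the sum of $w(0)-w(s)+\lambda\int_0^sw$ and a martingale of variance at most $2sn\kappa$. Since $\|w\|^2\le t\kappa$,
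\[
\sup_{s\le t}v(s)^2\lesssim t\,\hat\kappa_N(1/t)\lesssim t\log t ,
\]
which gives the upper bound in \eqref{eq:time}. By stationarity $v$ is subadditive, so $v(s)\le(s/t)v(t)+C\sqrt{t\log t}$ for all $s$. Insert this in the identity $2\hat\kappa_N(\lambda')=\lambda'^2\int_0^\infty e^{-\lambda's}v(s)^2ds$ with $\lambda'=1/(Bt)\ge N^{-2}$ and $B\ge1$. By \eqref{eq:lap},
\[
c\log t\le\frac{4Bv(t)^2}t+\frac{C'\log t}B ,
\]
with $c,C'$ independent of $B$. Choosing $B$ large, and $t_0\ge B$, completes the proof of Theorem \ref{thm}.

\section{The Boltzmann--Gibbs principle}\label{sec:bg}

\subsection{Terms controlled by the noise}
Let $H_1(p)=p$, $H_2(p)=p^2-1$ and $H_3(p)=p^3-3p$. For $s\le3$, $\mathbf m\in\{1,2,3\}^s$ and a kernel $K$ on $\Lambda^s$, put
\[
I_{\mathbf m}(K)=\sum_{\mathbf x}\one_{\ne}(\mathbf x)K(\mathbf x)\prod_{j=1}^sH_{m_j}(p_{x_j}),
\]
where $\one_{\neq}$ indicates that $x_1,\dots,x_s$ are distinct.

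\begin{lemma}\label{lem:noise}
There are linear functionals $\cW_{\mathbf m}$ on kernels with $\cW(I_{\mathbf m}(K))=\cW_{\mathbf m}(\one_{\ne}K)$ and the following properties.
\begin{enumerate}
\item[(a)] $|\cW_{\mathbf m}(K)|\lesssim\|K\|_-$.
\item[(b)] If $K$ is regular and even, then $|\cW_{\mathbf m}(K)|\lesssim1$ in each of these cases: $s=3$; $s=2$ and $m_1=m_2$; $s=2$ and $K(x,y)=0$ for $|x-y|>1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For tuples of distinct sites let $g(\mathbf x)=E[w\prod_jH_{m_j}(p_{x_j})\,|\,r]$. Bessel's inequality, applied to $w$ and to each $w\circ\sigma_b-w$, gives
\[
\lambda\sum_{\mathbf x}\|g(\mathbf x)\|^2+\sum_{b,\mathbf x}\|g(\sigma_b\mathbf x)-g(\mathbf x)\|^2\lesssim\kappa ,
\]
where $\sigma_b$ acts on sites as a transposition. For any other tuple $\mathbf x$, let $g(\mathbf x)$ be the mean of $g(\mathbf x')$ over the tuples of distinct sites with $|x'_j-x_j|\le1$ for all $j$. Two tuples of distinct sites at bounded distance are connected by a bounded number of the $\sigma_b$. Hence $\lambda\|g\|^2+\|\nabla g\|^2\lesssim\kappa$, where $\nabla$ is the discrete gradient on $\Lambda^s$. Define
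\[
\cW_{\mathbf m}(K)=\frac1{n(1+\sqrt\kappa)}\sum_{\mathbf x\in\Lambda^s}E[g(\mathbf x)K(\mathbf x)] .
\]
Then (a) follows from the Cauchy--Schwarz inequality in Fourier variables.

In (b), Lemma \ref{lem:Y}(b) gives $\|\check K-E\check K\|\lesssim1$, so $\|K-EK\|_-\lesssim1$ because $2s\ge4$. The mean $E\check K$ is $O(n)$ and is supported on $\sum_jk_j=0$, so also $\|EK\|_-\lesssim1$ if $s=3$. If $s=2$, translation and reflection give $Eg(x,y)=-Eg(y,x)$. For $m_1=m_2$ the function $g$ is symmetric, so $Eg=0$. In the last case only the antisymmetric part of $EK$ contributes. Its Fourier coefficients are $O(n\omega_{k_1})\one_{k_1+k_2=0}$, so (a) applies.
\end{proof}

\subsection{Transfer of the noise to the positions}
For any family $h(y)$, $y\in\Lambda$, of functions of $r$, we have
\begin{equation}\label{eq:diag}
\partial_yh(y)=c_h(y)+\nabla^*v_h(y),\qquad c_h(y)=\sum_iD_{y,i}(\nabla h)_{y,i},\qquad v_h(y,i)=D_{y,i}h(y+e_i),
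\end{equation}
where $\nabla^*$ is the adjoint of $\nabla$. If $h(y)=\int e^{\ii a\cdot y}\omega_a^{-1}Y_a\,da$, then
\begin{equation}\label{eq:cv}
\sum_ye^{-\ii l\cdot y}c_h(y)=\int\chi(a,l)D_{a-l}Y_a\,da,\qquad
\|v_h\|\le\min\Big\{\|Dh\|,\int\frac{\|DY_a\|}{\omega_a}\,da\Big\}.
\end{equation}
Here $\Pi(e^{-\ii l\cdot y}\phi_a)=\chi(a,l)\phi_{a-l}$ with $|\chi|\le1$, and the last bound is Minkowski's inequality.

\begin{lemma}\label{lem:tr}
Let $Y_a\in\cO_\rho$ be odd, with wave vector $-a$, and let $h$ be as above. Then $c_h$ is regular and even, and
\[
\cW\Big(\int\delta_aY_a\,da\Big)=\cW(I_2(c_h))+O(1+\|h\|_{(1)}).
\]
In particular the error is $O(1)$ if $\|Y_a\|_{(1)}\lesssim\omega_a$.
\end{lemma}

\begin{proof}
The components of $\nabla h$ are regular, hence so is $c_h$. For $f=I_1(h)$,
\[
Af=-\sum_y\partial_y^*h(y)+I_{1,1}(\partial_zh(y))+I_2(\partial_yh(y)),\qquad\sum_y\partial^*_yh(y)=\int\delta_aY_a\,da .
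\]
By \eqref{eq:diag}, $\one_{\ne}\partial_zh(y)=\partial_zh(y)-\one_{z=y}(c_h+\nabla^*v_h)$. Also $\|\nabla^*v_h\|_-\le\|v_h\|$. Therefore Lemma \ref{lem:noise}, \eqref{eq:emb} and \eqref{eq:res} give
\begin{equation}\label{eq:tr}
\cW\Big(\int\delta_aY_a\,da\Big)=\cW(I_2(c_h))+\cW_{1,1}(\partial_zh(y))+O\Big(1+\|v_h\|+\|f\|_++\frac{|E[Jf]|}n\Big).
\end{equation}
Now $\|\partial_zh(y)\|_-\le\|Dh\|$ because $\partial_z=(\nabla^*D)_z$, and $\|v_h\|\le\|Dh\|$. The last two error terms are $O(\|h\|)$.
\end{proof}

\subsection{Transfer in the presence of kinetic energy}
To estimate $\cW(I_2(c_h))$ we repeat the argument with a factor $\theta_x$ in the test function. For $Y_{l,u}\in\cO_\rho$ odd, with wave vector $-l-u$, vanishing unless $u\ne0$ and $\omega_l\le2\omega_u$, set
\begin{equation}\label{eq:hQ}
h(x,y)=\iint e^{\ii l\cdot x+\ii u\cdot y}\frac{Y_{l,u}}{\omega_u}\,dl\,du,\qquad
Q^2=\iiint\frac{\omega_a^2\,\|D_aY_{l,u}\|^2}{\omega_u^2(\omega_u^2+\omega_a^2)}\,da\,dl\,du .
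\end{equation}
Recall that $\partial_x$ differentiates in $q_x$. Discrete gradients in a variable of a kernel are written $\nabla_x$, $\nabla_y$.

\begin{lemma}\label{lem:tr2}
We have $\|\partial_xh(x,y)\|_-\lesssim Q$ and
\[
\Big|\cW\Big(\iint\hat\theta_l\,\delta_uY_{l,u}\,dl\,du\Big)+2\cW_{1,1}(\partial_x^*h(x,y))\Big|\lesssim1+Q+\sqrt\lambda\,\|h\| .
\]
\end{lemma}

\begin{proof}
Directly from the definitions, $\|\partial_zh(x,y)\|_-\le Q$. The Fourier coefficient of $\partial_xh(x,y)$ at $(l',u)$ is
\begin{equation}\label{eq:coef}
\omega_u^{-1}\int\omega_{l-l'}D_{l-l'}Y_{l,u}\,dl,\qquad\text{where }\ \omega_{l-l'}\le2\omega_u+\omega_{l'} .
\end{equation}
Jensen's inequality in $l$ and the substitution $a=l-l'$ give $\|\partial_xh(x,y)\|_-\lesssim Q$.

The kernels $\nabla_xh$ and $\nabla_yh$ are regular, and so is $h_0(y)=h(y,y)$, since $\int\omega_u^{-1}du\lesssim1$. Apply \eqref{eq:diag} in $y$, for each $x$, to write $\partial_yh(x,y)=c(x,y)+\nabla_y^*v$. Then $c$ is regular and even. Minkowski's inequality in $u$ and \eqref{eq:int} give
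\[
\|\nabla_y^*v\|_-\le\|v\|\le\int\omega_u^{-1}\Big(\int\|DY_{l,u}\|^2dl\Big)^{1/2}du\lesssim1 .
\]

We now move the diagonal of $h$ by one step. Let
\[
h^\sharp(x,y)=(\one_{x=y+e_1}-\one_{x=y})h_0(y),\qquad\tilde h=h+h^\sharp,\qquad f=I_{2,1}(\tilde h).
\]
The kernel $h^\sharp$ is regular, and $\tilde h$ vanishes on the diagonal. By orthogonality of Hermite polynomials, $E[Jf]=0$ and $\|f\|_+^2\lesssim\lambda\|\tilde h\|^2+\|\nabla\tilde h\|^2$. So \eqref{eq:res} gives $|\cW(Af)|\lesssim1+\sqrt\lambda\|h\|$. Using $p_x\theta_x=H_3(p_x)+2p_x$ and $p_y^2=\theta_y+1$, we compute
\begin{equation}\label{eq:Af}
Af=I_{2,1,1}(\partial_z\tilde h)+I_{3,1}(\partial_x\tilde h)+I_{2,2}(\partial_y\tilde h)-2I_{1,1}(\partial^*_x\tilde h)-I_2\Big(\sum_y\partial_y^*\tilde h\Big),
\end{equation}
where $\tilde h=\tilde h(x,y)$ throughout. The two-variable kernels here vanish on the diagonal, and
\[
\one_{\ne}\partial_z\tilde h=\partial_z\tilde h-\one_{z=x}\partial_x\tilde h-\one_{z=y}\partial_y\tilde h .
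\]
Apply $\cW$ to \eqref{eq:Af}, pass to the functionals $\cW_{\mathbf m}$, and split $\tilde h=h+h^\sharp$.

The contribution of $h$ to the first three terms is $O(1+Q)$. Indeed, Lemma \ref{lem:noise}(a) and \eqref{eq:emb} cover $\partial_zh$, $\partial_xh$ and $\nabla^*_yv$, while Lemma \ref{lem:noise}(b) covers $\cW_{2,1,1}(\one_{z=y}c)$ and $\cW_{2,2}(c)$.

The contribution of $h^\sharp$ to all five terms is $O(1)$. First, $\|\partial_zh^\sharp\|_-\le\|Dh^\sharp\|\lesssim1$. Next, $\partial_xh^\sharp$, $\partial_yh^\sharp$ and $\partial^*_xh^\sharp$ are regular, even and supported on $|x-y|\le1$. Finally, $\sum_y\partial_y^*h^\sharp(x,y)$ is a discrete gradient of the regular kernel $\partial^*_xh_0(x)$, so its norm $\|\cdot\|_-$ is bounded.

What remains is the contribution of $h$ to the last two terms, which is minus the quantity in the statement.
\end{proof}

The coupling of the kinetic energy to two sound modes is measured by
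\[
\tau(u,k)=\cW\big(\hat\theta_{-u-k}\,\delta_u\hat r_k\big),\qquad\Sigma=\iint\rho_k\,|\tau(u,k)|\,du\,dk<\infty .
\]

\begin{lemma}\label{lem:kin}
\begin{enumerate}
\item[(a)] There is $m$ such that, for all odd $Y_{l,u}\in\cO_\rho$,
\[
\Big|\cW\Big(\iint\hat\theta_l\,\delta_uY_{l,u}\Big)\Big|^2\lesssim1+\iint_{u\ne0}\frac{\|Y_{l,u}\|_{(m)}^2}{\omega_l^2+\omega_u^2}\,dl\,du .
\]
\item[(b)] If $Y_{l,u,a}\in\cO_\rho$ is even, then $|\cW(\iiint\hat\theta_l\,\delta_u\delta_aY_{l,u,a})|\lesssim1$.
\item[(c)] If $c$ is a regular even kernel on $\Lambda$, then $|\cW(I_2(c))|\lesssim1+\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For the part $\omega_l>2\omega_u$, use Lemma \ref{lem:noise}(a) and Lemma \ref{lem:O}(c). For the other part use Lemma \ref{lem:tr2}. Both $Q^2$ and $\|h\|^2$ are at most $\iint\omega_u^{-2}\|Y_{l,u}\|^2_{(1)}$. The Fourier coefficients of $\partial^*_xh$ are given by \eqref{eq:coef} with $\delta$ in place of $D$. So Lemma \ref{lem:O}(c) yields $\|\partial_x^*h\|_-^2\lesssim\iint\omega_u^{-2}\|Y_{l,u}\|_{(m)}^2$.

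(b) Since $\delta_u$ and $\delta_a$ commute, we may assume that $Y_{l,u,a}=0$ unless $0<\omega_a\le\omega_u$. Let $Y_{l,u}=\int\delta_aY_{l,u,a}\,da\in\cO_\rho$. Use Lemma \ref{lem:O}(c), integrate in $l$ by \eqref{eq:int}, and then in $a$ by \eqref{eq:vol}. This gives $\int\|Y_{l,u}\|_{(m)}^2dl\lesssim\omega_u^2$, and (a) concludes.

(c) We have $I_2(c)=\int\hat\theta_l\,\check c(l)dl$. Two applications of Lemma \ref{lem:Y}(b) give
\[
\check c(l)=E\check c(l)+\int\alpha_{l,u}\,\rho_{-l-u}\,\delta_u\hat r_{-l-u}\,du+\iint\delta_u\delta_aY_{l,u,a}\,du\,da
\]
with $\alpha_{l,u}=O(1)$ and $Y\in\cO_\rho$ even. The first term contributes a multiple of $\cW(\hat\theta_0)=0$, the second $O(\Sigma)$, and the third $O(1)$ by (b).
\end{proof}

\begin{proposition}\label{prop:sigma}
$\Sigma\lesssim1$.
\end{proposition}

The proof of this proposition occupies the next two sections.

\begin{proof}[Proof of Proposition \ref{prop:bg}]
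We may assume that $Y_{a,a',a''}=0$ unless $0<\omega_{a'}\le\omega_a$. Let $Y_a=\iint\delta_{a'}\delta_{a''}Y_{a,a',a''}\in\cO_\rho$. Using Lemma \ref{lem:O}(c) twice, then \eqref{eq:int} in $a''$ and \eqref{eq:vol} in $a'$, we get $\|Y_a\|_{(1)}\lesssim\omega_a$. Lemma \ref{lem:tr} and Lemma \ref{lem:kin}(c) give the bound $C(1+\Sigma)$, and Proposition \ref{prop:sigma} concludes.
\end{proof}

\section{Decoupling of Sound and Heat Modes}\label{sec:dec}
Fix $M\ge2$ and let
\[
\mathcal R=\{(u,k):\rho_k>0,\ M\omega_k\le\omega_u\le1/M\}.
\]
In this section and the next, $l=-u-k$, the function $\alpha(u,k)$ is supported in $\mathcal R$ with $|\alpha|\le1$, and $\iint_\alpha F$ stands for $\iint\alpha(u,k)\rho_kF\,du\,dk$. On $\mathcal R$ we have $\omega_u/2\le\omega_l\le2\omega_u$ and $\omega_u\ge\sqrt\lambda$.

The energy mode $\frac12\hat\theta_l+\hat U_l$ does not propagate, while the sound mode $u$ oscillates much faster than the sound mode $k$. Their product therefore averages out. The next lemma makes this precise, and plays the role of the Riemann--Lebesgue estimates of \cite[Section 5]{HO}.

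\begin{lemma}\label{lem:dec}
$\displaystyle\Big|\cW\Big(\iint_\alpha\delta_u\big[(\tfrac12\hat\theta_l+\hat U_l)\hat r_k\big]\Big)\Big|\lesssim1+\frac\Sigma M$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:tr2} to $Y_{l,u}=\alpha(u,k)\rho_k\hat r_k$, which belongs to $\cO_\rho$ because the constant $n$ is an elementary observable. Here $\lambda\|h\|^2\lesssim1$, and $D_a\hat r_k=n\one_{a=-k}$ gives
\begin{equation}\label{eq:Qb}
Q^2\le\iint_{\mathcal R}\rho_k^2\,\frac{\omega_k^2}{\omega_u^4}\,du\,dk\lesssim1 .
\end{equation}
Hence, with $h$ as in \eqref{eq:hQ},
\begin{equation}\label{eq:kin}
\tfrac12\cW\Big(\iint_\alpha\hat\theta_l\,\delta_u\hat r_k\Big)=-\cW_{1,1}(\partial^*_zh(z,y))+O(1).
\end{equation}

Next apply \eqref{eq:tr} to $Y'_u=\int\alpha\rho_k\hat r_k\hat U_l\,dk$. The associated kernel is $h'(y)=\sum_xU_xh(x,y)$. Since $\hat U_l$ is centered and $Y'_u$ is odd, Lemma \ref{lem:Y}(b) gives $\|Y'_u\|_{(1)}\lesssim1$. Thus $\|v_{h'}\|\lesssim1$ by \eqref{eq:cv}, and $f'=I_1(h')$ satisfies
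\[
\|f'\|_+^2=\int\frac{\lambda+\gamma\omega_u^2/2}{\omega_u^2}\|Y'_u\|^2du\lesssim1,\qquad
\frac{|E[Jf']|}n\le\int\frac{\|\check j(-u)\|\,\|Y'_u\|}{\omega_u}\,du\lesssim1 .
\]
In the formula \eqref{eq:cv} for $\check c_{h'}(l')$, the integrand lies in $\cO_\rho+\rho_{l'-u}\cO$ and vanishes unless $0<\omega_u\le1/M$. This set has measure $O(M^{-2})$, so the integral of $\rho_{l'-u}$ over it is $O(M^{-1})$. Therefore $Mc_{h'}$ is regular. By Lemma \ref{lem:kin}(c),
\begin{equation}\label{eq:pot}
\cW\Big(\iint_\alpha\delta_u(\hat U_l\hat r_k)\Big)=\cW_{1,1}(\partial_zh'(y))+O(1+\Sigma/M).
\end{equation}

Add \eqref{eq:kin} and \eqref{eq:pot}. The large terms cancel, because $\partial_z\cH=\sum_x\partial_zU_x$:
\[
\partial_zh'(y)-\partial_z^*h(z,y)=\sum_x(\partial_zU_x)\big(h(x,y)-h(z,y)\big)+\sum_xU_x\,\partial_zh(x,y)+\partial_zh(z,y).
\]
The first kernel on the right is a finite sum of products of $V'(r_b)$, $b\ni z$, with a discrete gradient of $h$ in its first variable. It is regular and even, so Lemma \ref{lem:noise}(b) applies. The second has Fourier coefficients $\alpha\rho_k\omega_k\omega_u^{-1}\hat U_l$ at $(k,u)$, so its norm $\|\cdot\|_-$ is bounded by the computation in \eqref{eq:Qb}. The third has norm $O(Q)$ by Lemma \ref{lem:tr2}. Hence $\cW_{1,1}$ is $O(1)$ on each of them.
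\end{proof}

\section{Equipartition of Energy}\label{sec:equi}
It remains to replace the potential energy in Lemma \ref{lem:dec} by a multiple of the kinetic energy. The factor is close to $\|\hat U_l\|^2$, the configurational heat capacity at wave vector $l$.

\begin{lemma}\label{lem:equi}
There are numbers $\mathsf c_l=\|\hat U_l\|^2+O(\omega_l^{1/2})$, $l\ne0$, independent of $\alpha$ and $M$, such that
\[
\cW\Big(\iint_\alpha\delta_u(\hat U_l\hat r_k)\Big)=\iint_\alpha\mathsf c_l\,\tau(u,k)+O(1+\Sigma/M).
\]
\end{lemma}

\begin{proof}
Since $\hat U_l$ is even and centered, Lemma \ref{lem:O}(b) gives
\[
\hat U_l=\int\delta_aG_{l,a}\,da,\qquad G_{l,a}=\int\delta_{a'}G_{l,a,a'}\,da',
\]
where $G_{l,a,a'}\in\cO$ is even and may be taken to vanish unless $0<\omega_{a'}\le\omega_a$. By \eqref{eq:comm},
\begin{gather*}
\iint_\alpha\delta_u(\hat U_l\hat r_k)=\int\delta_aY_a\,da+\int\delta_uY''_u\,du,\\
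Y_a=\iint_\alpha\delta_u(\hat r_kG_{l,a}),\qquad Y''_u=\int\alpha\rho_kG_{l,-k}\,dk .
\end{gather*}
Both families are odd and belong to $\cO_\rho$. By \eqref{eq:vol} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:small}
\int\rho_k\one\{\omega_k\le s\}\,dk\lesssim s .
\end{equation}
Hence $MY''_u\in\omega_u\cO$ and $\|MY''_u\|_{(1)}\lesssim\omega_u$. By Lemmas \ref{lem:tr} and \ref{lem:kin}(c), the contribution of $Y''$ is $O((1+\Sigma)/M)$.

\emph{Size of $Y_a$.} By \eqref{eq:comm} again, $Y_a=\int\delta_uX_{u,a}\,du$ with
\[
X_{u,a}=\int\delta_{a'}\Big(\int\alpha\rho_k\hat r_kG_{l,a,a'}\,dk\Big)da'+\int\alpha\rho_kG_{l,a,-k}\,dk .
\]
The function in parentheses lies in $\cO_\rho$ and vanishes unless $0<\omega_{a'}\le\omega_a$. The last term lies in $\omega_a\cO$ by \eqref{eq:small}. Using Lemma \ref{lem:O}(c) and integrating first in $u$ by \eqref{eq:int}, we get $\|Y_a\|_{(1)}\lesssim\omega_a$. Lemma \ref{lem:tr} therefore replaces $\cW(\int\delta_aY_a)$ by $\cW(I_2(c))$, up to $O(1)$, where $\check c(l')=\int\chi(a,l')D_{a-l'}Y_a\,da$.

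\emph{The kernel $c$.} The derivative can fall on $G_{l,a}$, on $\delta_u$ or on $\hat r_k$. With $Z_{l,l'}=\int\chi(a,l')D_{a-l'}G_{l,a}\,da\in\cO$, we obtain
\begin{align*}
\check c(l')={}&\iint_\alpha\delta_u(\hat r_kZ_{l,l'})+\iint_\alpha\hat r_k\int\chi(a,l')\langle\phi_{a-l'},V''(r)\phi_u\rangle G_{l,a}\,da\\
&+\iint_\alpha\chi(l'-k,l')\,\delta_uG_{l,l'-k}.
\end{align*}
In the second term the integral in $a$ is a convolution, and $u$ ranges over a set of measure $O(M^{-2})$. So this term lies in $M^{-2}\cO_\rho$. In the third term the integral in $u$ lies in $\cO$, and $\omega_k\le M^{-2}$. So this term lies in $M^{-2}\cO$ by \eqref{eq:small}. By Lemma \ref{lem:kin}(c), both contribute $O((1+\Sigma)/M^2)$.

The function $Z_{l,l'}$ has wave vector $l-l'$, so $EZ_{l,l'}=n\,\mathsf c_l\one_{l=l'}$, which defines $\mathsf c_l$. This mean contributes exactly $\iint_\alpha\mathsf c_l\tau(u,k)$. By Lemma \ref{lem:Y}(b), the odd function $\int\alpha\rho_k\hat r_k(Z_{l,l'}-EZ_{l,l'})dk$ equals $\int\delta_aY_{l',u,a}\,da$ with $Y_{l',u,a}\in\cO_\rho$ even. It contributes $O(1)$ by Lemma \ref{lem:kin}(b).

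\emph{The constant $\mathsf c_l$.} Let $g(y)=\int e^{\ii a\cdot y}\omega_a^{-1}G_{l,a}\,da$. Then $\sum_y\partial^*_yg(y)=\hat U_l$, and $n\mathsf c_l=\sum_ye^{-\ii l\cdot y}Ec_g(y)$ by \eqref{eq:cv}. Since $\|G_{l,a,a'}\|^2_{(m)}\lesssim1+n\one_{a+a'=l}$, Lemma \ref{lem:O}(c) gives $\|G_{l,a}\|_{(1)}^2\lesssim\omega_a^2+\one\{\omega_l\le2\omega_a\}$. Hence $\|g\|_{(1)}^2\lesssim\log(2+1/\omega_l)$. By \eqref{eq:diag} and integration by parts,
\[
\mathsf c_l=\frac1n\sum_yE\big[g(y)e^{-\ii l\cdot y}\partial_y\cH\big]+O(\omega_l\|Dg\|),\qquad
\|\hat U_l\|^2=\frac1n\sum_yE\big[g(y)\,\partial_y\hat U_{-l}\big].
\]
The difference $\partial_y\hat U_{-l}-e^{-\ii l\cdot y}\partial_y\cH=\sum_x(e^{-\ii l\cdot x}-e^{-\ii l\cdot y})\partial_yU_x$ is $O(\omega_l)$ in $L^2(\mu)$. Thus $\big|\mathsf c_l-\|\hat U_l\|^2\big|\lesssim\omega_l\|g\|_{(1)}\lesssim\omega_l^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sigma}]
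On $\mathcal R$ we have $0<\omega_l\le2/M$, so $|\frac12+\mathsf c_l|\ge\frac14$ there once $M$ is large. Combine Lemmas \ref{lem:dec} and \ref{lem:equi}, and choose $\alpha$ to cancel the phase of $(\frac12+\mathsf c_l)\tau(u,k)$. This gives
\[
\iint_{\mathcal R}\rho_k|\tau(u,k)|\,du\,dk\lesssim1+\Sigma/M .
\]
Outside $\mathcal R$, apply Lemma \ref{lem:kin}(a) to $Y_{l,u}=\alpha'(u,k)\rho_k\hat r_k$, where $\alpha'$ is supported in $\mathcal R^c$ and cancels the phase of $\tau$. Since $\omega_l^2+\omega_u^2\gtrsim\omega_k^2+\omega_u^2$,
\[
\Big(\iint_{\mathcal R^c}\rho_k|\tau|\Big)^2\lesssim1+\int\rho_k^2\int\frac{\one\{\omega_u<M\omega_k\text{ or }\omega_u>1/M\}}{\omega_k^2+\omega_u^2}\,du\,dk\lesssim\log M .
\]
Therefore $\Sigma\le C\sqrt{\log M}+C\Sigma/M$ with $C$ independent of $M$. Taking $M\ge2C$ completes the proof.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:static}}\label{app:static}
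The law of $r_b$ under $\mu$ has density $e^{-V}g$, where $g$ is even and, by Pr\'ekopa's theorem, log-concave. Thus $g(s)$ is nonincreasing in $|s|$, and $Ee^{V(r_b)/2}\le\int e^{-V/2}/\int e^{-V}$. By Assumption \ref{ass}, uniformly in $N$,
\begin{equation}\label{eq:tail}
Ee^{c_0r_b^2/4}\le C,\qquad Ee^{sV'''(r_b)^2}\le C_s\quad\text{for every }s>0 .
\end{equation}

Let $\Omega$ carry $r_0$ with law $\mu$ and an independent standard Brownian motion $W$ in $\mathbb R^\bB$, with filtration $\mathcal F_t$. In this appendix $E$ is the expectation on $\Omega$, and $r_t$ is the stationary solution of
\[
dr_t=-\Pi V'(r_t)\,dt+\sqrt2\,\Pi\,dW_t ,
\]
whose generator is $-\cN$. Let $\Phi_{t,s}$ be its flow. Let $R_{t,s}u$ be the value at time $t$ of the solution of $\dot v=-\Pi(V''(r_t)v)$, $v_s=\Pi u$. By convexity, $R_{t,s}$ has operator norm at most $e^{-c_0(t-s)}$.

Let $\cD$ be the gradient with respect to $r_0$ and the Cameron--Martin directions of $W$. In the direction $(u,\eta)$ the derivative of $r_t$ is $R_{t,0}u+\sqrt2\int_0^tR_{t,s}\dot\eta_s\,ds$. Hence the operator norm of $\cD r_t$ is bounded by a constant. For fixed $N$, all variables below and their gradients have moments of all orders.

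By the Bakry--\'Emery criterion, Gross's inequality and tensorization (see \cite{BGL}), we have $\operatorname{Ent}(\Psi^2)\le CE|\cD\Psi|^2$ with $C$ depending only on $c_0$. The entropy inequality then gives, for $X\ge0$ and $s>0$,
\begin{equation}\label{eq:ent}
s\,E[X\Psi^2]\le CE|\cD\Psi|^2+E[\Psi^2]\log Ee^{sX}.
\end{equation}

\begin{lemma}\label{lem:lsi}
Let $\xi=(1+V'''(r_{t,b})^2)^{1/2}$. For $p\ge4$ and $\varepsilon>0$,
\[
\|\xi F\|_{L^p}\le\varepsilon\|\cD F\|_{L^p}+C_{p,\varepsilon}\|F\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Since $V^{(4)}$ is bounded, $|\cD\xi|\le C$. Use \eqref{eq:ent} with $X=\xi^2$ and $\Psi=\xi^{p/2-1}|F|^{p/2}$. By \eqref{eq:tail} and H\"older's inequality, after division by $\|\xi F\|_{L^p}^{p-2}$,
\[
s\|\xi F\|_{L^p}^2\le C_p\|\cD F\|^2_{L^p}+C_{p,s}\|F\|_{L^p}^2 .
\]
Next use \eqref{eq:ent} with $s'$ in place of $s$, $X=\one\{|F|>e^{s'/2}\|F\|_{L^2}\}$ and $\Psi=|F|^{p/2}$. Then $Ee^{s'X}\le2$ and $E[(1-X)|F|^p]\le e^{s'}\|F\|_{L^2}^2\|F\|_{L^p}^{p-2}$, so
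\[
(s'-1)\|F\|_{L^p}^2\le C_p\|\cD F\|_{L^p}^2+s'e^{s'}\|F\|_{L^2}^2 .
\]
Choose first $s$ and then $s'$ large.
\end{proof}

For a random field $u:\Omega\to\mathbb C^\bB$ and a random operator $T$ with values in $\mathbb C^\bB$, put
\[
\|u\|_p^p=\frac1n\sum_bE|u_b|^p,\qquad\|T\|_{S_p}^p=\frac1nE\operatorname{tr}(TT^*)^{p/2}.
\]
Call a family of fields \emph{good} if each field is translation covariant up to a deterministic phase, and $\|u\|_p+\|\cD u\|_{S_p}$ is bounded over the family for every $p\ge4$. Times and $N$ count among the indices of the family. Plane waves are good, and so is $\psi(r_t)$ for each $\psi$ allowed in an elementary observable. By H\"older's inequality for Schatten norms, pointwise products of good fields are good. By Jensen's inequality, so are conditional expectations of good fields given $\mathcal F_t$.

\begin{lemma}\label{lem:prop}
If $u$ is good, then so are $e^{c_0(t-s)/2}R_{t,s}u$ and $e^{c_0(t-s)/2}R_{t,s}^{\mathsf T}u$.
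\end{lemma}

\begin{proof}
Let $v_t=R_{t,s}u$, so that $\|v_t\|_2\lesssim e^{-c_0(t-s)}$. By covariance, the law of $|v_{t,b}|$ depends only on the direction of $b$. By Jensen's inequality for the diagonal of a positive matrix, $\sum_b|\cD v_{t,b}|^p\le\operatorname{tr}(\cD v_t\cD v_t^*)^{p/2}$. Lemma \ref{lem:lsi} therefore gives
\begin{equation}\label{eq:vp}
\|v_t\|_p+\|V'''(r_t)v_t\|_p\le\varepsilon\|\cD v_t\|_{S_p}+C_{p,\varepsilon}e^{-c_0(t-s)} .
\end{equation}
Differentiating the linear equation, we get
\[
\cD v_t=R_{t,s}\cD u-\int_s^tR_{t,t'}\operatorname{diag}\big(V'''(r_{t'})v_{t'}\big)\,\cD r_{t'}\,dt' .
\]
Consequently
\[
\|\cD v_t\|_{S_p}\le C_pe^{-c_0(t-s)}+C\int_s^te^{-c_0(t-t')}\|V'''(r_{t'})v_{t'}\|_p\,dt' .
\]
Insert \eqref{eq:vp} with $C\varepsilon\le c_0/4$ and apply Gronwall's lemma. This bounds $\|\cD v_t\|_{S_p}$, and then $\|v_t\|_p$, by $C_pe^{-c_0(t-s)/2}$. The transpose solves the same equation with time reversed, and no adaptedness was used.
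\end{proof}

Say that a family of functions $F$ on $\bG$, each having a wave vector, is \emph{admissible} if, for every $m\ge0$ and all good $\mathcal F_t$-measurable fields $u_1,\dots,u_m$, the field $D^{m+1}F(r_t)[u_1,\dots,u_m,\cdot]$ is good.

Since $\Pi=R_{t,t}$ preserves good fields, elementary observables are admissible. If $F$ and $G$ are admissible, so is $\langle DF,DG\rangle$. Indeed, by Leibniz's rule each of its derivative fields is a finite sum of derivative fields of one factor, with a derivative field of the other among the arguments.

We show that $\cN^{-1}F$ is admissible if $F$ is. For $I\subset\{0,\dots,m\}$ and $t'\ge t$ let $u_I(t')=D^{|I|}\Phi_{t',t}(r_t)[u_j,\,j\in I]$, where $u_0$ is a free argument. Then $u_{\{j\}}(t')=R_{t',t}u_j$, and for $|I|\ge2$
\begin{equation}\label{eq:duh}
u_I(t')=-\sum_\pi\int_t^{t'}R_{t',s}\Big(V^{(|\pi|+1)}(r_s)\prod_{I'\in\pi}u_{I'}(s)\Big)ds ,
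\end{equation}
where $\pi$ runs over the partitions of $I$ into at least two blocks. By Lemma \ref{lem:prop} and induction, $e^{c_0(t'-t)/4}u_I(t')$ is good if $0\notin I$. If $0\in I$, write $u_I(t')=T_I(t')u_0$. Transposing \eqref{eq:duh}, the same induction shows that $e^{c_0(t'-t)/4}T_I(t')^{\mathsf T}$ preserves good fields. By the chain rule and the Markov property, $D^{m+1}\cN^{-1}F(r_t)[u_1,\dots,u_m,\cdot]$ equals
\[
\sum_\pi\int_t^\infty E\Big[T_{I_0}(t')^{\mathsf T}\,D^{|\pi|}F(r_{t'})\big[(u_I(t'))_{I\in\pi,\,I\ne I_0},\,\cdot\,\big]\,\Big|\,\mathcal F_t\Big]dt' ,
\]
where $\pi$ now runs over all partitions of $\{0,\dots,m\}$ and $I_0$ is the block containing $0$. This field is good. For fixed $N$, the same formulas and the bound $|\Phi_{t,0}(r)|\le|r|+|\Phi_{t,0}(0)|$ show that $\cN^{-1}$ preserves smooth functions with polynomially growing derivatives.

Thus the brackets of any fixed order form an admissible family. For two of them, the case $m=0$ gives
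\[
|E\{F,G\}|\le n\,\|D\cN^{-1}F(r_0)\|_2\,\|DG(r_0)\|_2\lesssim n .
\]
For elementary observables the bound follows from \eqref{eq:tail}. \qed

\section{Auxiliary Estimates}\label{app:aux}

\begin{proof}[Proof of Lemma \ref{lem:O}]
(a) Stability under averages and convolutions follows from the definition, and each bracket has a parity. Since $\cN\hat r_a=\hat V'_a$, we have $D_aF=\{\hat V'_a,F\}$. Leibniz's rule then gives stability under $D_a$.

(b) For a bracket $F$ we have $F-EF=\int\delta_a\{F,\hat r_{-a}\}da$. Hence, for any $P$,
\[
FP=(EF)P+\{F,P\}+\int\delta_a\big(\{F,\hat r_{-a}\}P\big)da .
\]
Apply this with $F=F_1$ and $P=F_2\cdots F_s$ in the definition of $\cO$. By Proposition \ref{prop:static}, $EF_1=O(n)\one_{k_1=0}$. Also $\{F_1,\cdot\}$ is a derivation. So the first two terms give elements of $\cO$ with $s-1$ factors, or a constant $O(n)$ if $s=1$. Induction on $s$ gives the expansion and the bound $|EG|\lesssim n$.

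By (a), the derivation $\mathcal X=\int G_aD_a\,da$ preserves $\cO$, and $E[(G-EG)\Psi]=E[\mathcal X\Psi]$. Taking for $\Psi$ the formal power series $\exp(\sum_jt_jG^j)$, with $G^j\in\cO$, we find
\[
\operatorname{cum}(G,G^1,\dots,G^m)=\sum_{j=1}^m\operatorname{cum}(G^1,\dots,\mathcal XG^j,\dots,G^m).
\]
The cumulant bound follows by induction on $m$.

(c) Put $X=\int\phi_aF_a\,da$ and $\delta X=\int\delta_aF_a\,da$, so that $\|X\|^2_{(m)}\le\int\|F_a\|_{(m)}^2da$. Integration by parts and differentiation give
\[
E|\delta X|^2\le E|DX|^2+\sum_bE\big[V''(r_b)|X_b|^2\big],\qquad D\delta X=\delta(DX)+\Pi(V''(r)X).
\]
By \eqref{eq:ent} and \eqref{eq:tail}, $E|r_b\Psi|^2\lesssim E|\Psi|^2+E|D\Psi|^2$, also for tensor-valued $\Psi$. Iterating this, and using the polynomial growth of the derivatives of $V$, we get $\|V''(r_b)X_b\|_{(m)}\lesssim\|X_b\|_{(m')}$ for some $m'$. Sum the squares over $b$ and use induction on $m$.
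\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Y}]
(a) The first claim follows from Lemma \ref{lem:O}(a) for each fixed $k$. For $Y$ as in \eqref{eq:Y},
\begin{equation}\label{eq:DY}
D_aY=D_aG+\int\rho_k\hat r_kD_aG_k\,dk+\rho_aG_{-a},
\end{equation}
and $\int\rho_a\,da\le1$. This gives the second claim.

(b) We have $EG_k=0$ unless $k=u$. After removing $\alpha\rho_u\hat r_u$ we may therefore assume that all $G_k$ are centered. If $Y$ is even, we may take the $G_k$ odd, and then $\alpha=0$. The bound on $EY$ follows from Lemma \ref{lem:O}(b). Expand $G_k=\int\delta_aG_{k,a}\,da$ and use \eqref{eq:comm}. The commutator term $\int\rho_kG_{k,-k}\,dk$ lies in $\cO$, and expanding it together with $G$ gives the formula for $Y^\circ$.

The covariance of $\hat r_kG_k$ and $\hat r_{k'}G_{k'}$ is a fourth cumulant plus two products of covariances. Cumulants vanish unless the wave vectors sum to zero, so this covariance is
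\[
O\big(n+n^2\one_{k=k'}+n^2\one_{k+k'=u}\big).
\]
Integrating against $\rho_k\rho_{k'}$ gives $\|Y^\circ\|\lesssim1$. Consequently any element of $\cO_\rho$ with wave vector $u'$ has squared norm $O(1+\rho_{u'}^2+n\one_{u'=0})$.

By \eqref{eq:DY}, $D_{a_1}\cdots D_{a_m}Y^\circ$ lies in $\cO_\rho+\sum_j\rho_{a_j}\cO$ and has wave vector $u'=u+\sum_ja_j$. For $m=1$ the coefficient of $\rho_{a_1}$ is centered. Integrating the squared norm over $a_1,\dots,a_m$ gives $\|D^mY^\circ\|\lesssim1$.
\end{proof}

\end{document}
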